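# The Square-Root-Logarithmic Threshold for TSP with Time Windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** In TSP with time windows, a vehicle moving in a metric space must serve as many of $n$ requests as possible, each during its own time interval. The best known polynomial-time approximation ratio has been $O(\log^2 n)$ since 2004, and a constant ratio had not been ruled out. We show that the correct exponent of $\log n$ is $1/2$. We give a deterministic polynomial-time $O(\sqrt{\log n\log\log n})$-approximation for arbitrary metrics and windows. Conversely, even on trees, every constant-factor approximation is NP-hard, and a $(\log n)^{1/2-\varepsilon}$-approximation would put NP in deterministic quasi-polynomial time.

## 1. Introduction

An instance of *TSP with time windows* (TW-TSP, also called orienteering with time windows) consists of a set $V$ of $n$ requests, a metric $d$ on $V$, and a closed interval $W_v$ for each $v\in V$. Distinct requests may share a location. Distances and window endpoints are integers written in binary.

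A *route* is a sequence of *visits* $(v_1,t_1),(v_2,t_2),\dots$ with $t_{j+1}\ge t_j+d(v_j,v_{j+1})$. It *serves* $v$ if it contains a visit $(v,t)$ with $t\in W_v$. Let $\mathrm{OPT}$ be the largest number of requests served by one route. Section 5 treats prescribed endpoints, rewards and service times.

Azar and Vardi [3] studied the online problem with service times. They showed that no bounded competitive ratio is possible once windows are shorter than half the diameter. We address the underlying question of how well arbitrary windows can be handled when all requests are known.

### Previous results

- Bansal, Blum, Chawla and Meyerson [4] gave an $O(\log^2 n)$-approximation. They also gave an $O(\log n)$-approximation for *Deadline TSP*, where all windows start at time zero. To our knowledge these are still the best published polynomial-time ratios in terms of $n$; see also [16].
- Chekuri, Korula and Pál [6, 7] obtained $O(\max\{\log \mathrm{OPT},\log\Lambda\})$, where $\Lambda$ is the ratio of the longest window to the shortest.
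- In quasi-polynomial time, Chekuri and Pál [8] obtained $O(\log\mathrm{OPT})$. Chekuri and Korula [6] conjectured that this ratio is achievable in polynomial time.
- Friggstad and Swamy [10] gave a constant-factor approximation for Deadline TSP in time $n^{O(\log(n\Delta))}$, where $\Delta$ is the largest distance.
- The only inapproximability result we know for TW-TSP is the APX-hardness inherited from orienteering [5]. Garg, Khanna and Kumar [11] proved $\Omega(\log n/\log\log n)$ hardness for the more general problem in which each request has *many* windows.

### New results

**Theorem 1.** Consider TW-TSP on trees, with all edge lengths and window endpoints integers of magnitude $O(n)$.

1. For every constant $c$, approximation within a factor $c$ is NP-hard.
2. For every $\varepsilon>0$, no quasi-polynomial-time algorithm achieves ratio $(\log n)^{1/2-\varepsilon}$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog} n})$.

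**Theorem 2.** Let $K=\max\{\mathrm{OPT},4\}$. In arbitrary metrics, TW-TSP has a deterministic polynomial-time approximation algorithm with ratio
$$O\big(\sqrt{\log K\,\log\log K}\big).$$
Ratio $O(\sqrt{\log K})$ is achievable in time $n^{O(\log\log n)}$ times a polynomial in the input size.

The two bounds match up to a factor $(\log n)^{o(1)}$. Theorem 2 proves the undirected case of the Chekuri–Korula conjecture with an almost quadratically better ratio. It also improves the polynomial-time ratio for Deadline TSP.

The proofs use two external results: the hardness of Label Cover, and a constant-factor approximation for orienteering without windows.

### Ideas and their sources

Both bounds come from balancing $i+h/i$, where $h$ is the number of nested time scales and $i$ is a number of consecutive scales.

In the hard instances, a good route serves one request from every scale at each leaf. If the underlying formula is unsatisfiable, a route that follows the prescribed schedule for $i$ further scales reaches only an $O(1/i)$ fraction of the leaves. A route that leaves the schedule sooner gains at most $i$ requests per time unit by doing so.

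The set system is in the style of Feige [9], used as an allocation problem as in [13]. Recursive amplification on trees with a concavity argument appears in [11], and the $1/i$ decay is the critical-branching phenomenon of Halperin and Krauthgamer [12]. Our addition is to enforce the schedule with one window per request, by making all scales compete for the vehicle's time.

The algorithm modifies recursive greedy [8]. After every $i$ levels of recursion, it either solves a plain orienteering problem on the currently available requests or discards them. Discarding costs a factor $h/i$, and greedy collisions cost a factor $i$. These losses add instead of multiplying.

To reach polynomial time, we show that the midpoints guessed by the recursion can be drawn from short lists whose logarithmic sizes telescope. This uses hitting sets, as in [18], and a randomly shifted dissection, as in [1]. A different route to polynomial time, for general submodular rewards and with ratio $2^{O(\sqrt{\log n\log\log n})}$, is due to Rohwedder [17].

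Logarithms are base 2, and $x_+=\max\{x,0\}$.

## 2. Hardness

The notation of this section is local to it. Fix an integer $i\ge2$, let $h=i^2$, and define
$$a_k=1+k/8,\qquad \varphi_k(x)=(1-x/a_k)_+^2\qquad(0\le k\le h,\ x\ge0).$$
Each $\varphi_k$ is convex and nonincreasing, with values in $[0,1]$.

### 2.1 A set system

We use the following consequence of the PCP theorem and parallel repetition [2, 15]; see [9] for regularity.

**Label Cover.** Given a 3-CNF formula of size $N$ and $0<\delta\le1/2$, one can construct in time $N^{O(\log(1/\delta))}$ a biregular bipartite graph $(U,U',E)$, alphabets $\Sigma$ and $\Sigma'=\mathbb F_2^t$ of size $\delta^{-O(1)}$, and maps $\pi_e:\Sigma\to\Sigma'$ for $e\in E$. A labeling *satisfies* $e=uu'$ if $\pi_e$ maps the label of $u$ to the label of $u'$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise, every labeling satisfies at most a $\delta$ fraction.

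We may assume that all vertices have the same degree. To arrange this, replace each vertex of $U$ by $|U'|$ copies, each vertex of $U'$ by $|U|$ copies, and each edge by a complete bipartite graph. The optimal fraction is unchanged, as one sees by choosing a random copy of each vertex.

Take $\delta=(2a_hh)^{-2}$. Put $Y=U\cup U'$, $m=|Y|$ and $\Omega=E\times\mathbb F_2^t\times\mathbb F_2$. Define
$$
\begin{aligned}
S(u,a)&=\{(e,z,\sigma):u\in e,\ \langle z,\pi_e(a)\rangle+\sigma=0\}&&(u\in U,\ a\in\Sigma),\\
S(u',b)&=\{(e,z,\sigma):u'\in e,\ \langle z,b\rangle+\sigma=1\}&&(u'\in U',\ b\in\Sigma').
\end{aligned}
$$
These sets have a common size $s$, and $|\Omega|=ms$. If a labeling $\alpha$ satisfies every edge, the sets $S(y,\alpha(y))$, $y\in Y$, partition $\Omega$.

Index both alphabets by $\mathbb Z_q$, where $q=\max\{|\Sigma|,|\Sigma'|\}$, repeating labels if necessary. Fix an order on each set $S(y,a)$.

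**Lemma 3.** Suppose the formula is unsatisfiable. Take any finite multiset of the sets $S(y,a)$, and let $X$ be the number of its members that contain a uniformly random element of $\Omega$. For $0\le k<h$,
$$\mathbb E\,\varphi_k(X)\ \ge\ \varphi_{k+1}(\mathbb EX)-h^{-2}.$$

*Proof.* The multiset gives each vertex a list of labels, with multiplicities. For $e=uu'$, let $2\mu_e$ be the total length of the lists of $u$ and $u'$.

Call $e$ *exceptional* if $\mu_e<a_{k+1}$ and the two lists contain a pair satisfying $e$. Choosing a random label from every nonempty list satisfies each exceptional edge with probability at least $(2a_h)^{-2}$. Hence the fraction of exceptional edges is at most $(2a_h)^2\delta=h^{-2}$.

Fix a nonexceptional edge $e$ and write $\mu=\mu_e$. We claim that
$$\mathbb E[\varphi_k(X)\mid e]\ge\varphi_{k+1}(\mu).\tag{1}$$
If $\mu\ge a_{k+1}$, the right side is zero. Otherwise $\mu\le a_k$, because $\mu$ is a multiple of $1/8$. Conditioned on $e$, we have $X=\mu+Z$, where
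$$Z=\frac12\sum_{b\in\Sigma'}c_b(-1)^{\langle z,b\rangle+\sigma}.$$
Here $c_b$ is the number of labels in the list of $u$ that project to $b$, minus the multiplicity of $b$ in the list of $u'$.

The lists contain no satisfying pair, so $\sum_b|c_b|=2\mu$. The variable $Z$ is symmetric. Orthogonality of characters and integrality of the $c_b$ give
$$\mathbb EZ^2=\tfrac14\sum_bc_b^2\ge\mu/2.$$

For $w,x\ge0$ we have $\frac12\big((w+x)^2+(w-x)_+^2\big)\ge w^2+x^2/2$. Taking $w=a_k-\mu$ and $x=|Z|$ yields
$$\mathbb E[\varphi_k(X)\mid e]\ge\varphi_k(\mu)+\frac{\mu}{4a_k^2}.$$
On the other hand,
$$\varphi_{k+1}(\mu)-\varphi_k(\mu)\le2\mu\Big(\frac1{a_k}-\frac1{a_{k+1}}\Big)\le\frac{\mu}{4a_k^2}.$$
This proves (1). Now average over $e$. Exceptional edges lose at most $h^{-2}$ in total, and convexity of $\varphi_{k+1}$ finishes the proof. ∎

### 2.2 The instance

Let $B=2hqms$, $T_0=3$, and
$$T_\ell=(2h+2)qms\,T_{\ell-1}=(1+1/h)B\,T_{\ell-1}\qquad(1\le\ell\le h).$$
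In particular, $T_h<9B^h$.

**The tree.** The tree $\mathcal G_0$ is a root joined to one leaf by an edge of length 1. In $\mathcal G_\ell$, the root is joined to $q$ *hubs*, indexed by $\mathbb Z_q$, by edges of length $sT_{\ell-1}$. For every
$$(c,r,\omega)\in\mathbb Z_q\times\{1,\dots,2h\}\times\Omega,$$
attach a copy of $\mathcal G_{\ell-1}$ by identifying its root with hub $c$. These $B$ copies are the *children* of $\mathcal G_\ell$.

Our tree is $\mathcal G_h$. Its copies of $\mathcal G_{h-j}$ are the *gadgets of depth $j$*. Each has $B^{h-j}$ leaves.

**The schedule.** The *slot* of depth 0 is $[0,T_h)$. All intervals in the schedule are half-open. A slot of length $T_\ell$, with $\ell\ge1$, is divided into $mq$ equal *shifts*, indexed by $(y,p)\in Y\times\mathbb Z_q$.

Each shift has $2h+2$ parts of length $sT_{\ell-1}$. The first and last parts are reserved for travel. The others are *rounds* $1,\dots,2h$. Each round is divided into $s$ child slots of length $T_{\ell-1}$.

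**Active pairs.** We define certain pairs (gadget, slot) of equal depth to be *active*. The pair of depth 0 is active. Suppose $(g,J)$ is active, and $J'$ is the $k$-th slot of round $r$ of shift $(y,p)$ of $J$. For every hub $c$ of $g$, make $(g',J')$ active, where $g'$ is the child $(c,r,\omega)$ of $g$ and $\omega$ is the $k$-th element of $S(y,p+c)$.

**The requests.** For every active pair $(g,[\tau,\tau'))$ and every leaf of $g$, create one request at that leaf with window $[\tau,\tau'-1]$.

There are $(qB)^j$ active pairs of depth $j$. Therefore
$$B^h\le n\le(h+1)(qB)^h=N^{O(h\log h)}.\tag{2}$$
The construction takes time $N^{O(h\log h)}$, and all its numbers are at most $T_h<9n$.

### 2.3 Satisfiable formulas

Let $\alpha$ satisfy all edges. For an active pair $(g,J)$, we define recursively a tour of $g$ that starts and ends at its root and occupies $J$.

At depth $h$, go to the leaf, wait one time unit, and return. At a smaller depth, use shift $(y,p)$ as follows. Go to hub $c=\alpha(y)-p$. In each child slot, perform the tour of the active child at that hub. Finally, return to the root.

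For each hub $c$ and each $y$, exactly one shift $(y,p)$ uses $c$, and it has $p+c=\alpha(y)$. The sets $S(y,\alpha(y))$ partition $\Omega$, so every child of $g$ is toured exactly once.

By induction, the tour of $\mathcal G_h$ reaches every leaf. While waiting there, it serves one request of each depth $0,\dots,h$. Thus
$$\mathrm{OPT}\ge(h+1)B^h.\tag{3}$$

### 2.4 Unsatisfiable formulas

Fix any route. Call an active pair $(g,J)$ *used* if the route visits a leaf of $g$ at a time in $J$. The parent pair of a used pair is also used.

Leaves under different hubs of $g$ are farther apart than the length of a round of $J$. Hence:

> (∗) During one round of $J$, the route visits leaves under at most one hub of $g$.

A used pair therefore has at most one used child pair per child slot, and at most $B$ in all. So there are at most $B^j$ used pairs of depth $j$.

**Lemma 4.** Let $(g,J)$ be a used pair of depth $j\le h-i$. At most a $17/i$ fraction of the depth-$(j+i)$ gadgets inside $g$ belong to a used pair whose slot lies in $J$.

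*Proof.* For a gadget $g'$ inside $g$, let $X(g')$ count the used pairs $(g',J')$ with $J'\subseteq J$. Then $X(g)=1$.

Suppose $g'$ has children and $X(g')=x$. The $x$ corresponding slots contain $2hqmx$ rounds. Consider one of them, say round $r$ of shift $(y,p)$. Let $c$ be the hub given by (∗), or an arbitrary hub if no leaf of $g'$ is visited in that round. Place the set $S(y,p+c)$ in the copy $\{c\}\times\{r\}\times\Omega$ of $\Omega$. Do this for all the rounds.

Each child $g''$ of $g'$ lies in at least $X(g'')$ placed sets. The placed sets have total size $Bx$, so an average child lies in exactly $x$ of them.

Apply Lemma 3 in each of the $2hq$ copies of $\Omega$ and average. Since $\varphi_k$ is nonincreasing and $\varphi_{k+1}$ is convex, a uniformly random child $g''$ satisfies
$$\mathbb E\,\varphi_k(X(g''))\ge\varphi_{k+1}(X(g'))-h^{-2}\qquad(0\le k<h).$$
Iterating, a uniformly random depth-$(j+i)$ gadget $g^*$ inside $g$ satisfies
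$$\Pr[X(g^*)=0]=\mathbb E\,\varphi_0(X(g^*))\ge\varphi_i(1)-\frac i{h^2}\ge1-\frac{16}i-\frac1i.\qquad∎$$

For each served request, fix a visit that serves it, say at leaf $v$ and time $t$. The active pairs $(g,J)$ with $v\in g$ and $t\in J$ form a chain of depths $0,\dots,D$. All of them are used. The request was created by one of them, say the one of depth $j$. We count two kinds of requests.

*Requests with $j>D-i$.* Distinct leaves are at distance at least 2, and slots have integer endpoints. Thus, for our fixed route, $\lfloor t\rfloor$ determines both $v$ and the chain. Each value of $\lfloor t\rfloor$ accounts for at most $i$ such requests. Their number is at most $iT_h<9iB^h$.

*Requests with $j\le D-i$.* Here $v$ lies in one of the gadgets counted by Lemma 4 for the pair that created the request. Their number is at most
$$\sum_{j=0}^{h-i}B^j\cdot\frac{17}i\,B^{h-j}\le17iB^h.$$

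Consequently,
$$\mathrm{OPT}\le26\,iB^h.\tag{4}$$

### 2.5 Proof of Theorem 1

The gap between (3) and (4) exceeds $i/26$. For constant $i$ the reduction takes polynomial time, which proves part 1.

For part 2, take $i=\lceil\log^C N\rceil$ for a constant $C$. The reduction takes quasi-polynomial time, and (2) gives $\log n=O(i^{2+1/C}\log i)$. If $C$ is large enough in terms of $\varepsilon$, then $(\log n)^{1/2-\varepsilon}=o(i)$. A quasi-polynomial-time algorithm with that ratio would therefore decide satisfiability in quasi-polynomial time. ∎

## 3. A good route with few choices at each split

We now turn to Theorem 2. This section shows that half of an optimal route can be organized into binary trees whose split points come from short precomputed lists.

Shift time so that all windows lie in $[1,T-1]$ for an integer $T$. Partition $[0,T]$ into *atoms*: each window endpoint is an atom, and so is each connected component of the remainder. Number the atoms $1,\dots,M$ in time order, so that $M\le4n+1$.

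The window $W_v$ is the union of the atoms $\mathrm{lo}(v),\dots,\mathrm{hi}(v)$. Atoms $1$ and $M$ lie in no window. A *range* $[a,a']$ is an interval of atom indices. Put $G=\lceil\log(nM)\rceil$.

### 3.1 Candidate lists

Define the *ellipse*
$$\mathrm{El}(u,u',R)=\{x\in V:d(u,x)+d(x,u')\le R\}.$$
The ellipse of two visits $(u,t),(u',t')$ is $\mathrm{El}(u,u',t'-t)$. The triangle inequality shows that subsequences of routes are routes. It also gives:

> **Nesting.** If $p_1,p_2,p_3,p_4$ is a route, the ellipse of $p_2,p_3$ is contained in the ellipse of $p_1,p_4$.

A *box* is a nonempty set of the form $\mathrm{El}(u,u',R)\times[a,a']$. There are at most $n^3M^2$ boxes, and each has at most $2^G$ elements.

**Lemma 5.** In polynomial time we can compute sets $C(u,u',a,a',g)\subseteq V\times[a,a']$, for all $u,u'\in V$, all ranges $[a,a']$ and all integers $0\le g\le G$, with the following properties.

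1. The set has size $O(2^gG^2)$.
2. For every box $P=\mathrm{El}(u,u',R)\times[a,a']$, the set meets every box $P'\subseteq P$ with $|P'|\ge2^{-g}|P|$.

*Proof.* As $R$ varies, the boxes $P$ form a chain. For each $s\in\{0,\dots,G\}$, let $P_s$ be the largest one with size in $[2^s,2^{s+1})$, if there is one.

Consider all boxes contained in $P_s$ that have at least $2^{-g-1}|P_s|$ elements. For any subfamily of them, some element of $P_s$ lies in at least a $2^{-g-1}$ fraction of the subfamily. The greedy algorithm therefore hits all of them with $O(2^g\log(n^3M^2))=O(2^gG)$ elements. Take the union of these hitting sets over $s$. ∎

### 3.2 Guide forests

A *waypoint* is a triple $(x,\theta,b)$ consisting of a request, a time in $[0,T]$ and an atom index. We do not require $\theta$ to lie in atom $b$.

A *guide forest* consists of the following data.

- A sequence of waypoints whose pairs $(x,\theta)$ form a route and whose indices $b$ are nondecreasing.
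- An ordered forest of full binary trees whose leaves are, in order, the gaps between consecutive waypoints. Each node thus has a left waypoint $(u,\theta,a)$, a right waypoint $(u',\theta',a')$, and a *range* $[a,a']$.
- For each internal node, a *cost* $g\in\{0,\dots,G\}$ such that the waypoint $(x,\cdot,b)$ between its children satisfies $(x,b)\in C(u,u',a,a',g)$.
- A set of *marked* leaves. Each carries a visit $(v,t)$ with $t\in W_v$, such that $(u,\theta),(v,t),(u',\theta')$ is a route and the leaf's range is the single atom containing $t$. Different marked leaves carry different requests.

Inserting the carried visits among the waypoints gives a route. The forest is used only in the analysis.

**Lemma 6.** Let $k=\mathrm{OPT}\ge1$, $H=\lceil\log(4k)\rceil$ and $L=\lceil\log(32H)\rceil$. There is a guide forest of height at most $H$ such that:

1. it has at least $k/2$ marked leaves;
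2. the range of each root contains atom $1$ or atom $M$;
3. the costs on every root-to-leaf path sum to at most $\Gamma_0:=40(L+1)G+H$.

*Proof.* Take an optimal route with exactly $k$ visits. Define $(v_j,t_j)$ for all integers $j$ as follows. Indices $2z-1$ and $2z$ both denote the $z$-th visit, for $1\le z\le k$. For $j\le0$ use $(v_1,0)$, and for $j>2k$ use $(v_{2k},T)$. Call the $k$ intervals $[2z-1,2z]$ *items*.

For $j\le j'$, define the box
$$Q[j,j']=\mathrm{El}(v_j,v_{j'},t_{j'}-t_j)\times[\operatorname{atom}(t_j),\operatorname{atom}(t_{j'})].$$
By nesting, these boxes are monotone under inclusion of index intervals. For integers $c,y$, put
$$f_c(y)=\log\big|Q[c-\lfloor2^y\rfloor,\,c+\lfloor2^y\rfloor]\big|,\qquad \Delta_y(c)=f_c(y)-f_c(y-L-1).$$
The function $f_c$ is nondecreasing with values in $[0,G]$. Hence $0\le\Delta_y(c)\le G$, and telescoping gives
$$\sum_{y=1}^H\Delta_y(c)\le(L+1)G.\tag{5}$$

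**A random dissection.** Choose $\xi$ uniformly from $\{0,\dots,2^H-1\}$. For $0\le y\le H$, the *cells of height $y$* are the intervals $[\xi+j2^y,\xi+(j+1)2^y]$, $j\in\mathbb Z$. The *rank* of an integer $c$ is the largest $y\le H$ with $c\equiv\xi\pmod{2^y}$. Set
$$\rho(c)=\lfloor2^{\operatorname{rank}(c)-L}\rfloor,\qquad c^\pm=c\pm\rho(c).$$
When we split at $c$, we will give up the visits strictly between $c^-$ and $c^+$ in exchange for freedom in choosing the waypoint.

Call an item *unsafe* if some integer $c$ is at distance less than $4\rho(c)$ from it. For $L\le y\le H$, there are $8\cdot2^{y-L}$ integers at distance less than $4\cdot2^{y-L}$ from a given item. Each has rank $y$ with probability at most $2^{-y}$. So the item is unsafe with probability at most $8H2^{-L}\le1/4$.

The *load* of an item is $\sum_{y=1}^H\Delta_y(c_y)$, where $c_y$ is the midpoint of the height-$y$ cell containing it. All these midpoints lie in $[1-2^{H-1},2k+2^{H-1}]$, which contains at most $10k$ integers.

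A given integer is the midpoint of a height-$y$ cell with probability $2^{-y}$, and that cell contains at most $2^y$ items. By (5), the expected total load is at most $10k(L+1)G$. The expected number of items with load above $40(L+1)G$ is therefore at most $k/4$.

Fix $\xi$ so that at least $k/2$ items are safe and have load at most $40(L+1)G$. Call these items *good*.

**The forest.** The roots are the height-$H$ cells containing a good item. There is either one such cell or two adjacent ones. Every node of positive height that contains a good item gets its two halves as children. The marked leaves are the good items.

If a cell $[c,c']$ of height $y$ contains a good item, safety gives
$$\rho(c),\rho(c')<2^y/4.\tag{6}$$
If $y\ge1$, its midpoint $\mu$ has rank $y-1$, so $\rho(\mu)=\lfloor2^{y-L-1}\rfloor\le2^y/4$. It follows that
$$c^+\le\mu^-\le\mu^+\le(c')^-.\tag{7}$$
In particular, every node $[c,c']$ of the forest satisfies $c^+\le(c')^-$.

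**The waypoints.** For each endpoint $c$ of a node, we will choose $(x_c,b_c)\in Q[c^-,c^+]$ and set $\theta_c=t_{c^-}+d(v_{c^-},x_c)$. Then
$$(v_{c^-},t_{c^-}),\ (x_c,\theta_c),\ (v_{c^+},t_{c^+})$$
is a route. Whatever choices we make, (7) shows that the waypoints form a route with nondecreasing atom indices.

By (6), both endpoints of a good item have $\rho=0$. So the item, carrying its original visit, meets the conditions for a marked leaf.

For a root $[c,c']$, (6) gives $(c')^--c^+>2^{H-1}\ge2k$. Hence $c^+\le0$ or $(c')^->2k$, which implies $b_c=1$ or $b_{c'}=M$. This proves properties 1 and 2.

Choose the waypoints of root endpoints arbitrarily, and proceed downward. Consider an internal node $[c,c']$ of height $y$ with midpoint $\mu$, and put
$$P=\mathrm{El}(x_c,x_{c'},\theta_{c'}-\theta_c)\times[b_c,b_{c'}].$$
Nesting, (6) and (7) give
$$Q[\mu^-,\mu^+]\subseteq P\subseteq Q[c^-,(c')^+]\subseteq Q[\mu-2^y,\mu+2^y].$$
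Thus $|Q[\mu^-,\mu^+]|\ge2^{-g}|P|$ for $g=\lceil\Delta_y(\mu)\rceil$. By Lemma 5 we can choose
$$(x_\mu,b_\mu)\in Q[\mu^-,\mu^+]\cap C(x_c,x_{c'},b_c,b_{c'},g).$$
Give the node cost $g$.

The internal nodes on any root-to-leaf path contain a common good item. Their total cost is at most its load plus $H$. This proves property 3. ∎

### 3.3 Homes

Fix the forest of Lemma 6. The *home* of a carried request $v$ is the highest node on the path to its leaf whose range is contained in $[\mathrm{lo}(v),\mathrm{hi}(v)]$. The leaf itself has this property and the root does not. So the home exists and has a parent. Call $v$ *forward* if its home is a left child.

Reflecting time by $t\mapsto T-t$ turns the forest into a guide forest for the reflected instance with the reflected lists. It exchanges left and right children. We run the algorithm below on both instances, and may therefore assume that **at least $k/4$ requests are forward**.

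Let $v$ be forward, and let $\nu$ be a node on the path to its leaf, with range $[a,a']$. Then
$$
\begin{cases}
a\le\mathrm{hi}(v)<a'&\text{if $\nu$ is strictly above the home},\\
\mathrm{lo}(v)\le a\le a'\le\mathrm{hi}(v)&\text{otherwise}.
\end{cases}\tag{8}
$$
For the first case, note that the home and its parent have the same left endpoint. The parent's range must therefore extend past $\mathrm{hi}(v)$, and ranges only grow toward the root.

## 4. The algorithm

We use the following result [4]. Given two points of a finite metric and a length budget at least their distance, one can find in polynomial time a walk between them, within the budget, that visits at least one third as many points as the best such walk. Points may have multiplicities.

As in [6], this gives a *quota subroutine*. Given $A\subseteq V$, $w,w'\in A$ and $\kappa\le|A|$, let $R^*$ be the minimum length of a $w$–$w'$ walk visiting at least $\kappa$ points of $A$. The subroutine finds a $w$–$w'$ walk of length at most $R^*$ that visits at least $\kappa/3$ points of $A$.

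Indeed, the algorithm of [4] reaches $\kappa/3$ points for every budget at least $R^*$. Binary search finds a successful integer budget $R$ such that $R-1$ is unsuccessful or infeasible. Hence $R\le R^*$.

### 4.1 The recursive procedure

Fix an integer $i\ge1$ and put $h=i^2$. The procedure
$$\mathrm{Search}(u,t,u',a,a',A,F,j,\Gamma,\lambda)$$
seeks a route from the visit $(u,t)$ to $u'$. Here $j\le h$ is the recursion depth, $\Gamma$ is a cost budget and $\lambda$ is a target value. The two sets of requests always satisfy
$$A\subseteq\{v:\mathrm{lo}(v)\le a,\ a'\le\mathrm{hi}(v)\},\qquad F\subseteq\{v:a\le\mathrm{hi}(v)<a'\}.\tag{9}$$
Thus requests in $A$ are available throughout the range, while requests in $F$ expire inside it. The two sets are disjoint.

For $S\subseteq A\cup F$, define
$$\operatorname{val}(S)=\big(3i+((-j)\bmod i)\big)\,|S\cap A|+4i\,|S\cap F|,$$
where the residue lies in $\{0,\dots,i-1\}$. Every request has weight between $3i$ and $4i$.

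If $\lambda\le0$, the procedure returns the direct move to $u'$, with $S=\emptyset$. Otherwise it generates the candidates below. Each candidate is a route together with a set $S\subseteq A\cup F$ of requests that the route serves. Among the candidates with $\operatorname{val}(S)\ge\lambda$, the procedure returns one that finishes earliest. If there is none, it fails.

**Stop candidates.** Let $[\tau,\tau']$ be the closure of the union of atoms $a,\dots,a'$. It is contained in the window of every request in $A$. For all $w,w'\in A$ and $1\le\kappa\le|A|$, obtain a walk from the quota subroutine. Start it at time $\max\{\tau,t+d(u,w)\}$. If it ends by time $\tau'$, continue directly to $u'$, and let $S$ be the set of points of $A$ on the walk.

**Split candidates**, generated only when $j<h$. Put
$$A^\circ=\begin{cases}\emptyset&\text{if }i\mid j,\\A&\text{otherwise.}\end{cases}$$
For every integer $0\le g\le\min\{\Gamma,G\}$, every $(x,b)\in C(u,u',a,a',g)$ and every $\lambda_1\in\{0,\lambda/h,2\lambda/h,\dots,\lambda\}$, do the following.

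1. Set
$$A_1=A^\circ\cup\{v\in F:\mathrm{lo}(v)\le a,\ b\le\mathrm{hi}(v)\},\qquad F_1=\{v\in F:\mathrm{hi}(v)<b\}.$$
Call $\mathrm{Search}(u,t,x,a,b,A_1,F_1,j+1,\Gamma-g,\lambda_1)$.
2. If that call returns a set $S_1$ and finishing time $t_1$, set
$$A_2=A^\circ\setminus S_1,\qquad F_2=F\setminus(F_1\cup S_1),\qquad\lambda_2=\lambda-\operatorname{val}(S_1).$$
Call $\mathrm{Search}(x,t_1,u',b,a',A_2,F_2,j+1,\Gamma-g,\lambda_2)$.
3. If that call returns $S_2$, concatenate the two routes and take $S=S_1\cup S_2$.

Both calls satisfy (9), and $S_1\cap S_2=\emptyset$. Write $\operatorname{val}_1,\operatorname{val}_2$ for their value functions, keeping $\operatorname{val}$ for that of the parent.

Every request in $A_1$ or $A_2$ weighs at least one more in the parent than in the child. If it comes from $A^\circ$, then $i\nmid j$ and the residue drops by one. If it comes from $F$, its weight drops from $4i$ to at most $4i-1$. Requests in $F_1$ or $F_2$ keep their weight. Therefore
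$$\operatorname{val}(S_1)\ge\operatorname{val}_1(S_1)+|S_1\cap A_1|,\qquad\operatorname{val}(S_2)\ge\operatorname{val}_2(S_2).\tag{10}$$
In particular, every completed split candidate has value at least $\lambda$.

**Running time.** For each $g\le G$, a call makes $O(2^gG^2h)$ recursive calls with budget $\Gamma-g$. By induction on the remaining depth, a call at depth 0 generates at most
$$2^\Gamma\cdot\big(O(hG^3)\big)^h\tag{11}$$
calls in total. We will have $h=O(G)$, so all routes and numbers have polynomial encoding length. The running time is (11) times a polynomial in the input size.

### 4.2 Analysis on a block

A *block* of the guide forest is a connected set of internal nodes together with all their children. It is a full binary tree. A block *owns* a forward request if the request's home is a non-root node of the block.

Fix a block of height at most $h$. For a node $\nu$ of the block, let $O_\nu$ be the set of owned requests whose marked leaves are at or below $\nu$ in the forest. Define $\beta_h=1$ and, for $j<h$,
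$$\beta_j=(1+1/h)\beta_{j+1}+\begin{cases}1/i&\text{if }i\mid j,\\0&\text{otherwise.}\end{cases}$$
Exactly $i$ indices in $\{0,\dots,h-1\}$ are divisible by $i$. Hence $1\le\beta_j\le2(1+1/h)^h<6$.

**Lemma 7.** Let $\nu$ have depth $j$ in the block and waypoints $(u,\theta,a)$ and $(u',\theta',a')$. Suppose that $t\le\theta$, that $A,F$ satisfy (9), and that $\Gamma$ is at least the total cost of the block's internal nodes on any downward path from $\nu$. If
$$\lambda\le|O_\nu\cap(A\cup F)|/\beta_j,$$
then $\mathrm{Search}(u,t,u',a,a',A,F,j,\Gamma,\lambda)$ succeeds and finishes by time $\theta'$.

*Proof.* We use induction upward from the leaves of the block. If $\lambda\le0$, the direct move finishes by $\theta'$. Otherwise it suffices to exhibit one candidate of value at least $\lambda$ that finishes by $\theta'$. Let $\kappa=|O_\nu\cap A|$.

*Case 1: $\kappa\ge\lambda/i$.* Let $(w,s)$ and $(w',s')$ be the first and last carried visits of requests in $O_\nu\cap A$. They satisfy
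$$\max\{\tau,t+d(u,w)\}\le s\le s'\le\tau',\qquad s'+d(w',u')\le\theta'.$$
The carried visits give a $w$–$w'$ walk of length at most $s'-s$ through $\kappa$ points of $A$. So the stop candidate for $w,w',\kappa$ is valid and finishes by $\theta'$. Its value is at least $3i\cdot\kappa/3\ge\lambda$.

This case covers every leaf $\nu$ of the block. For such a node, the homes of all requests in $O_\nu$ are at or above $\nu$. By (8) and (9), $O_\nu\cap F=\emptyset$, and so $\lambda\le\kappa$.

*Case 2: $\kappa<\lambda/i$.* Then $\nu$ has children $\nu_1,\nu_2$ in the block, and $j<h$. Put $\beta=\beta_{j+1}$ and
$$o_r=|O_{\nu_r}\cap(A^\circ\cup F)|\qquad(r=1,2).$$
Replacing $A$ by $A^\circ$ loses fewer than $\lambda/i$ requests of $O_\nu$ when $i\mid j$, and none otherwise. The definition of $\beta_j$ therefore gives
$$o_1+o_2\ge(1+1/h)\beta\lambda.\tag{12}$$

Consider the split that uses the cost $g$ of $\nu$ and the pair $(x,b)$ of its middle waypoint $(x,\theta_x,b)$. If $v\in O_\nu\cap F$, its home is strictly below $\nu$, by (8) and (9). Using (8) again:

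- If $v\in O_{\nu_1}$, either its home is $\nu_1$ and $v\in A_1$, or its home is below $\nu_1$ and $v\in F_1$.
- If $v\in O_{\nu_2}$, its home is strictly below $\nu_2$, because $v$ is forward. Hence $v\in F\setminus F_1$.

Thus $|O_{\nu_1}\cap(A_1\cup F_1)|\ge o_1$. Choose the largest allowed $\lambda_1$ with $\lambda_1\le o_1/\beta$. By induction, the first call succeeds and finishes by $\theta_x$.

Let $p=|S_1\cap A_1|$. None of the $o_2$ requests counted on the right lies in $F_1$. Since $S_1\subseteq A_1\cup F_1$, at most $p$ of them lie in $S_1$. Hence
$$|O_{\nu_2}\cap(A_2\cup F_2)|\ge o_2-p.$$
By (10), $\lambda_2\le\lambda-\lambda_1-p$. If $\lambda_1=\lambda$, then $\lambda_2\le0$. Otherwise $\lambda_1>o_1/\beta-\lambda/h$, and (12) yields
$$\lambda_2\le(1+1/h)\lambda-\frac{o_1}\beta-p\le\frac{o_2}\beta-p\le\frac{o_2-p}\beta.$$
In both cases the induction hypothesis applies to the second call. It succeeds and finishes by $\theta'$, which gives the required candidate. ∎

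### 4.3 Joining blocks

Fix $i$ and a budget $\Gamma$. We join calls by dynamic programming. The table is indexed by $(u',a',\kappa)\in V\times\{1,\dots,M\}\times\{0,\dots,n\}$. A nonempty entry holds a route ending at $u'$ and a set of at least $\kappa/(24i)$ requests that it serves, all with $\mathrm{hi}(v)<a'$.

Initialize each entry $(u,1,0)$ with the single visit $(u,0)$. Process entries in increasing order of their atom index. Suppose entry $(u_0,a_0,\kappa)$ finishes at time $t_0$. For all $u,u'\in V$, all $a_0\le a<a'$ and all integers $1\le o\le n-\kappa$, move directly to $u$ and call
$$\mathrm{Search}\big(u,\ t_0+d(u_0,u),\ u',\ a,\ a',\ \emptyset,\ \{v:a\le\mathrm{hi}(v)<a'\},\ 0,\ \Gamma,\ o/6\big).$$
If the call succeeds, offer the extended route to entry $(u',a',\kappa+o)$. Each entry keeps the offer that finishes earliest. Output the stored route that serves the most requests.

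A successful call serves at least $(o/6)/(4i)=o/(24i)$ requests. They all have $\mathrm{hi}(v)\ge a\ge a_0$, so none was counted earlier. Thus the table invariant is maintained.

**Lemma 8.** Consider a family of blocks whose roots are pairwise incomparable in the forest. Suppose each has height at most $h$, and its internal nodes have total cost at most $\Gamma$ on every downward path. If the blocks own $\kappa$ requests in total, the dynamic program serves at least $\kappa/(24i)$ requests.

*Proof.* Discard blocks that own nothing, and order the rest from left to right. We show by induction that after each block, with right waypoint $(u',\theta',a')$, the entry for $u'$, $a'$ and the number of requests owned so far finishes by $\theta'$.

Suppose the next block has root waypoints $(u,\theta,a)$ and $(u',\theta',a')$ and owns $o$ requests. By (8), all of these satisfy $a\le\mathrm{hi}(v)<a'$. In particular, $a<a'$.

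The waypoints form a route with nondecreasing atom indices. Hence the preceding entry has $a_0\le a$ and can reach $u$ by time $\theta$. For the first block, use the entry $(u,1,0)$. Since $o/6\le o/\beta_0$, Lemma 7 shows that the corresponding call succeeds and finishes by $\theta'$. ∎

### 4.4 Proof of Theorem 2

Try every $k\in\{1,\dots,n\}$ and both directions of time, and return the best route found. We analyze the run with $k=\mathrm{OPT}$ and at least $k/4$ forward requests. Let $H$, $L$ and $\Gamma_0$ be as in Lemma 6. Then $H=O(G)$ and $L=\Theta(\log H)$.

**Polynomial time.** Run the dynamic program with
$$i=\big\lceil\sqrt{H/L}\,\big\rceil,\qquad h=i^2,\qquad\Gamma=2G.$$
We have $h=O(1+H/\log H)=O(G/\log G)$. So (11) is $2^{O(G)}=n^{O(1)}$, and the algorithm runs in polynomial time.

For the analysis, give an internal node of cost $g$ the *length* $g/G+1/h$. Its *layer* is the integer part of the total length of its proper ancestors. The number of layers is at most
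$$1+\Gamma_0/G+H/h=O(L).$$
Hence some layer contains the parents of the homes of $\Omega(k/L)$ forward requests.

The connected components of that layer, together with their children, are blocks that own these requests. Their roots are pairwise incomparable, because layer numbers are nondecreasing along downward paths.

On a downward path within one layer, the nodes other than the last have total length less than 1. Such a path therefore has at most $h$ nodes and total cost at most $2G$. Lemma 8 applies, and the algorithm serves $\Omega(k/(Li))$ requests. Its ratio is
$$O(Li)=O\big(\sqrt{H\log H}\big)=O\big(\sqrt{\log K\log\log K}\big).$$

**Time $n^{O(\log\log n)}$.** Take $i=\lceil\sqrt H\,\rceil$ and $\Gamma=\Gamma_0$. Each whole tree of the forest is now a block satisfying the conditions of Lemma 8. The algorithm serves at least $k/(96i)$ requests, so its ratio is $O(\sqrt{\log K})$. The bound (11) is $2^{O(G\log G)}=n^{O(\log\log n)}$. ∎

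## 5. Variants and open problems

In the following reductions, requests whose windows become empty are discarded.

**Prescribed endpoints.** Suppose the vehicle starts at $s$ at time 0 and must reach $s'$ by time $T'$. Replace $W_v$ by $W_v\cap[d(s,v),\,T'-d(v,s')]$. This gives an equivalent instance without prescribed endpoints, so Theorem 2 applies. Theorem 1 also applies, because the tour in Section 2.3 starts and ends at the root.

**Service times.** Suppose request $v$ needs $\sigma_v$ units of uninterrupted service inside its window. Add $(\sigma_u+\sigma_v)/2$ to $d(u,v)$ for $u\ne v$, and shorten $W_v$ by $\sigma_v/2$ at each end. A visit then represents the midpoint of a service, and Theorem 2 applies after scaling to integers.

For hardness, multiply all lengths and times in Section 2 by $h+1$. The pause at each leaf then accommodates $h+1$ unit services, so (3) still holds. Service times cannot increase the optimum, so (4) holds too. Both approximation bounds therefore hold for the offline problem in the unit-service model of [3].

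**Rewards.** Scale nonnegative rewards so that the largest is $2n$, and round down. Replace each request by that many copies at the same location. This loses at most a factor of 2 and creates at most $2n^2$ requests. The weighted problem thus has a polynomial-time $O(\sqrt{\log n\log\log n})$-approximation.

**Open problems.** The lower-order factors between Theorems 1 and 2 remain undetermined. Our reduction uses both release times and branching. It does not rule out a polynomial-time constant ratio for Deadline TSP, or for TW-TSP on the line, which is NP-hard [14].
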